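\documentclass[12pt]{article}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{On the uniqueness and symmetry of $p$-energies\\ on Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for each $p\in(1,\infty)$, the Sierpi\'nski carpet carries only one self-similar $p$-energy, up to a constant factor, which is invariant under the reflections in the two midlines of the square. The proof examines the near extremals of the sharp inequality between two such energies by means of reflections and Clarkson's inequality. As an application, we confirm the conjecture of Barlow, Hattori, Hattori and Watanabe that a carpet cut from an anisotropic conductor becomes isotropic in the limit.
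\end{abstract}

\section{Introduction}
The $p$-Dirichlet integral
$$
\int_Q|Df|^pdx
$$
over the square $Q=[0,1]^2$ is self-similar: it is a fixed multiple of the sum of the energies of the rescaled restrictions of $f$ to the squares of a regular subdivision. It is also invariant under the symmetries of $Q$. These properties do not characterize it, since the Euclidean norm may be replaced by any norm which shares the symmetries of the square. We will show that this freedom disappears when holes are cut from $Q$ at every scale.

Fix an integer $\ell\ge3$ and a set $S\subset\{0,\dots,\ell-1\}^2$ with $N<\ell^2$ elements. Put $F_i(x)=(x+i)/\ell$ for $i\in S$, and let $K$ be the nonempty compact set with $K=\bigcup_{i\in S}F_i(K)$. We call $K$ a {\it carpet} if the following conditions hold.
\begin{enumerate}[(K1)]
\item The squares $F_i(Q)$ cover $\partial Q$.
\item They are permuted by the reflections $R_1x=(1-x_1,x_2)$ and $R_2x=(x_1,1-x_2)$.
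\item They are connected through common sides, and so are those among them which contain any given vertex.
\end{enumerate}
The {\it standard carpet} is obtained by taking $\ell=3$ and omitting the central square. We write $m$ for the self-similar probability measure on $K$ with equal weights, and we set
$$
\overline f=\int_Kf\,dm\quad\text{and}\quad V(f)=\int_K|f-\overline f|^pdm.
$$

\begin{defn}
Let $1<p<\infty$. A functional $E:C(K)\to[0,\infty]$ is a {\it $p$-energy} if it has the following properties.
\begin{enumerate}[(E1)]
\item $\F=\{E<\infty\}$ is a dense subspace of $C(K)$, $E^{1/p}$ is a seminorm on $\F$, and $E(1)=0$.
\item $E$ is lower semicontinuous with respect to uniform convergence.
\item $E(h\circ f)\le E(f)$ whenever $h:\R\to\R$ is $1$-Lipschitz.
\item There is $C$ such that $V(f)\le CE(f)$ for all $f\in C(K)$.
\item There is $\rho>0$ such that $E(f)=\rho\sum_{i\in S}E(f\circ F_i)$ for all $f\in C(K)$.
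\item $E(f\circ R_1)=E(f\circ R_2)=E(f)$ for all $f\in C(K)$.
\end{enumerate}
\end{defn}

The model for $p=2$ is the Dirichlet form of Brownian motion on the standard carpet. Such processes were constructed by Barlow and Bass \cite{BB} and by Kusuoka and Zhou \cite{KZ}. Both constructions pass to subsequences, and it was long unknown whether they give the same result. Barlow, Bass, Kumagai and Teplyaev \cite{BBKT} settled this by proving, for generalized carpets in every dimension, that the Dirichlet form which respects all local symmetries is unique up to a factor.

The nonlinear theory began with the work of Herman, Peirone and Strichartz on the gasket \cite{HPS}. On carpets, $p$-energies were constructed by Shimizu \cite{Sh} and Kigami \cite{Ki} for $p$ above the conformal dimension. Murugan and Shimizu then proved that {\it the standard carpet carries a $p$-energy for every $p\in(1,\infty)$} (Theorem 1.1 of \cite{MS}). Their functional is defined on a reflexive Banach space in which the continuous functions are dense, so it satisfies (E2) and is determined by its restriction to $C(K)$. They also showed that symmetric self-similar energies are comparable to one another, and they left open whether these are in fact proportional. To our knowledge, this has not been decided for any $p\neq2$. Our main result answers the question for all $p$.

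\begin{thm}\label{mainThm}
Suppose $K$ is a carpet and $1<p<\infty$. If $E$ and $E'$ are $p$-energies on $K$, there is $\Lambda>0$ such that
$$
E'(f)=\Lambda E(f),\quad f\in C(K).
$$
\end{thm}

Nothing in (E1)--(E6) relates the horizontal direction to the vertical one. So Theorem \ref{mainThm} also rules out anisotropic energies, which are outside the scope of \cite{BBKT} even for $p=2$.

\begin{cor}\label{SymmCor}
If $E$ is a $p$-energy on a carpet $K$ and $O$ is an isometry of $Q$ with $O(K)=K$, then $E(f\circ O)=E(f)$ for all $f\in C(K)$.
\end{cor}

This bears on an older problem. Let $P_0=Q$ and $P_{n+1}=\bigcup_{i\in S}F_i(P_n)$ be the successive stages in the construction of $K$. For a norm $\|\cdot\|$ on $\R^2$, the two effective conductances of $P_n$ are
$$
c^s_n=\inf\left\{\int_{P_n}\|Du\|^pdx:\ u\in\mathrm{Lip}(P_n),\ u|_{\{x_s=0\}}=0,\ u|_{\{x_s=1\}}=1\right\},\quad s=1,2.
$$
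Barlow, Hattori, Hattori and Watanabe \cite{BHHW1,BHHW2} studied the standard carpet with $p=2$ and $\|\xi\|^2=\xi_1^2+\xi_2^2/r$, where $r>0$. They proved that $c_n^1/c_n^2$ is eventually bounded above and below by positive constants independent of $r$, and they conjectured that it tends to $1$. We know of no earlier proof of this conjecture. It is a special case of our second theorem.

\begin{thm}\label{IsoThm}
Suppose $p\ge2$ and $K$ is the standard carpet, or any carpet which is symmetric about the diagonal $x_1=x_2$ and carries a $p$-energy. If $\|(\pm\xi_1,\pm\xi_2)\|=\|\xi\|$ for all $\xi\in\R^2$ and all choices of signs, then
$$
\lim_{n\to\infty}\frac{c_n^1}{c_n^2}=1.
$$
\end{thm}

One step of our proof, the midpoint argument, is modeled on the way Hynd and Seuffert \cite{HS} established the symmetry of the extremals of Morrey's inequality. They observed that reflections and averages of an extremal compete for the same sharp constant, and they applied Clarkson's inequality at the midpoint of two competitors to show that these coincide. We will consider the sharp constant in
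\begin{equation}\label{sharp}
E'(f)\le\Lambda E(f).
\end{equation}
From the reflected pieces of a single near extremal of \eqref{sharp}, we build near extremals which approximate any given $f\in\F$ uniformly. The midpoint argument converts this into approximation in energy, and it follows that every $f$ is an extremal.

To combine near extremals, we need the deficit $\Lambda E-E'$ to be convex. This is automatic for quadratic forms, and subtracting one form from another is also the starting point of \cite{BBKT}. It fails in general, as the example of two norms on the square shows. On a carpet, convexity is rescued by the following theorem. For $f\in\F$, let $\Gamma_f$ be the {\it energy measure} on $\Sigma=S^\N$ which gives the cylinder $[w]$ of a word $w=w_1\cdots w_n$ the mass $\rho^nE(f\circ F_{w_1}\circ\cdots\circ F_{w_n})$. It exists by (E5).

\begin{thm}\label{RankThm}
Suppose $E$ is a $p$-energy on a carpet, $f,g\in\F$, and $\nu=\Gamma_f+\Gamma_g$. There are bounded Borel functions $\alpha,\beta:\Sigma\to\R$ such that
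$$
\Gamma_{sf+tg}=|s\alpha+t\beta|^p\,\nu,\quad s,t\in\R.
$$
\end{thm}

For Brownian motion, this is Hino's theorem that planar carpets have martingale dimension one \cite{Hi}. We borrow his plan of blowing up a pair of functions and studying the image of their energy measure in the plane. Related dimension bounds in a general setting are due to Eriksson-Bique and Murugan \cite{EM}. Theorem \ref{RankThm} depends on the dimension of $K$ being less than two, and we make no claim about higher dimensional sponges.

Section \ref{PrelimSec} collects some basic estimates. We prove Theorem \ref{RankThm} in section \ref{RankSec} and carry out the reflection argument in section \ref{CrossSec}. Theorem \ref{mainThm} and Corollary \ref{SymmCor} follow in section \ref{UniqueSec}, and Theorem \ref{IsoThm} in section \ref{IsoSec}. The appendix contains an estimate near $\partial Q$. The only result we need from analysis on fractals is the existence theorem quoted above, which ensures that our theorems apply to the standard carpet.

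\section{Interpolation and traces}\label{PrelimSec}
From now on, $E$ is a $p$-energy on a carpet $K$. Unless we say otherwise, $C$ denotes a constant which depends only on $K$, $p$ and $E$. The estimates in this section are of a familiar kind (compare \cite{Ki,KZ,MS}), and we derive them directly from (E1)--(E6).

For $w\in S^n$, we write
$$
F_w=F_{w_1}\circ\cdots\circ F_{w_n},\quad Q_w=F_w(Q),\quad K_w=F_w(K),\quad f_w=f\circ F_w.
$$
We call $Q_w$ a {\it square} and $K_w$ a {\it cell} of level $n$. We also denote by $S(w)$ the set of the at most nine words $v\in S^n$ with $Q_v\cap Q_w\ne\emptyset$. By (K1), $\partial Q\subset K$, so two cells of the same level meet exactly where their squares do. An induction based on (K1) shows that (K3) holds for the squares of every level. In particular, $K$ is connected. Iterating (E5) gives
\begin{equation}\label{selfsim}
E(f)=\rho^n\sum_{w\in S^n}E(f_w).
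\end{equation}
Moreover, (E3) and the identity $4fg=(f+g)^2-(f-g)^2$ imply
\begin{equation}\label{product}
E(fg)\le C(E(f)+E(g))\quad\text{if }|f|,|g|\le1.
\end{equation}

A {\it horizontal ramp} is a function $\psi\in\F$ such that
$$
0\le\psi\le1,\quad \psi(0,\cdot)=0,\quad\psi(1,\cdot)=1,\quad\psi\circ R_2=\psi.
$$
A {\it vertical ramp} $\chi$ is defined by exchanging the two coordinates. Ramps exist: approximate a coordinate function by an element of $\F$, rescale and truncate it, and average the result with its reflection.

Suppose $\psi$ and $\chi$ are such ramps and $a$ is a function on the vertices of the squares of level $n$. We define $I_na:K\to\R$ by
\begin{equation}\label{interp}
(I_na)_w=a_{00}(1-\psi)(1-\chi)+a_{10}\psi(1-\chi)+a_{01}(1-\psi)\chi+a_{11}\psi\chi,
\end{equation}
where $a_{st}=a(F_w(s,t))$. These formulas agree on common sides, because $\psi(t,0)=\psi(t,1)$ and $\chi(0,t)=\chi(1,t)$. Hence $I_na\in\F$. Let $\osc_wa$ be the oscillation of $a$ over the four vertices of $Q_w$. If $G^{1/p}$ is any seminorm on $\F$ with $G(1)=0$, then
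\begin{equation}\label{interpEst}
G((I_na)_w)\le C(\osc_wa)^p\big(G(\psi)+G(\chi)+G(\psi\chi)\big).
\end{equation}
Except in section \ref{UniqueSec}, $I_n$ will be formed with one fixed pair of ramps.

\begin{lem}
We have $\rho N\ge\ell^p$. Consequently,
\begin{equation}\label{rhoBounds}
\rho\ell>1\quad\text{and}\quad\rho^2>N^{p-2}.
\end{equation}
\end{lem}
\begin{proof}
Take $a(x)=x_1$. Then $E(I_na)=(\rho N\ell^{-p})^nE(\psi)$ and $I_na\to x_1$ uniformly. By (E4), these energies cannot tend to $0$. This proves the first claim, and \eqref{rhoBounds} follows from $N<\ell^2$.
\end{proof}

A {\it crossing} is a compact connected subset of $K$ which meets two opposite sides of $Q$.

\begin{lem}\label{TraceLem}
Suppose $f\in\F$.
\begin{enumerate}[(i)]
\item If $\mu$ is a probability measure on $K$ whose projection to one of the axes is Lebesgue measure on $[0,1]$, then for each $k\ge0$
$$
\int_K|f-\overline f|^pd\mu\le CN^kV(f)+C(\rho\ell)^{-k}E(f).
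$$
\item The mean of $f$ over each side of $Q$ is within $CE(f)^{1/p}$ of $\overline f$. So is at least one value of $f$ on each crossing.
\item If $\rho>1$, then $\osc_Kf\le CE(f)^{1/p}$, and sets of bounded energy are equicontinuous.
\item If $\rho\le1$, then $p<2$ and $\|f-\overline f\|_{L^q(m)}\le CE(f)^{1/p}$ for some $q>p^*=2p/(2-p)$ which is independent of $f$.
\end{enumerate}
\end{lem}
\begin{proof}
For $x\in K$, let $w\in S^n$ be the beginning of the lexicographically first address of $x$, and put $M_n(x)=\overline{f_w}$. Then $M_0=\overline f$ and $M_n\to f$ uniformly. By Jensen's inequality and (E4),
\begin{equation}\label{telescope}
|M_{n+1}(x)-M_n(x)|^p\le NV(f_w)\le CE(f_w)\quad\text{and}\quad|M_k-\overline f|^p\le N^kV(f).
\end{equation}
As $\mu(K_w)\le\ell^{-n}$, \eqref{selfsim} gives $\int|M_{n+1}-M_n|^pd\mu\le C(\rho\ell)^{-n}E(f)$. Summing the $L^p(\mu)$ norms over $n\ge k$ proves (i).

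Assertion (ii) follows from (i) with $k=0$. Indeed, if a crossing $Z$ joins the left and right sides, we may take $\mu$ to be the image of Lebesgue measure under the Borel map $t\mapsto(t,\min\{s:(t,s)\in Z\})$.

If $\rho>1$, we sum the bound $|M_{n+1}-M_n|\le C\rho^{-n/p}E(f)^{1/p}$ to estimate $\osc_Kf$. Applying this to $f_w$ gives $\osc_{K_w}f\le C\rho^{-n/p}E(f)^{1/p}$ for $w\in S^n$, and (iii) follows.

If $\rho\le1$, then \eqref{rhoBounds} implies $p<2$ and $N^{1/p^*}\rho^{1/p}>1$. Choose $q>p^*$ with $N^{1/q}\rho^{1/p}>1$. In view of \eqref{telescope},
$$
\|M_{n+1}-M_n\|_{L^q(m)}\le C\Big(N^{-n}\sum_{w\in S^n}E(f_w)^{q/p}\Big)^{1/q}\le CN^{-n/q}\rho^{-n/p}E(f)^{1/p},
$$
which is summable.
\end{proof}

For $f\in C(K)$ and a vertex $x$ of level $n$, let $a^f_n(x)$ be the average of $\overline{f_w}$ over those $w\in S^n$ with $x\in Q_w$. Since \eqref{interp} is a convex combination, $I_na^f_n\to f$ uniformly, at a rate which does not depend on the ramps. We set
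$$
B_n(f)=\rho^n\sum_{w\in S^n}(\osc_wa^f_n)^p.
$$

\begin{lem}
For each $f\in C(K)$ and $w\in S^n$,
\begin{equation}\label{localOsc}
(\osc_wa_n^f)^p\le C\sum_{v\in S(w)}E(f_v),
\end{equation}
and
\begin{equation}\label{compare}
C^{-1}\sup_nB_n(f)\le E(f)\le C\liminf_{n\to\infty}B_n(f).
\end{equation}
Moreover, there is $c_0>0$ such that each $f\in\F$ satisfies
\begin{equation}\label{reverse}
\rho^n\sum_{w\in S^n}V(f_w)\ge c_0E(f)\quad\text{for all sufficiently large }n.
\end{equation}
\end{lem}
\begin{proof}
If $Q_v$ and $Q_{v'}$ share a side, we can compare both $\overline{f_v}$ and $\overline{f_{v'}}$ with the mean of $f$ over that side by Lemma \ref{TraceLem}(i). The squares at a vertex are connected through sides, so
$$
(\osc_wa_n^f)^p\le C\sum_{v\in S(w)}\left(N^kV(f_v)+(\rho\ell)^{-k}E(f_v)\right)
$$
for each $k\ge 0$. Choosing $k=0$ gives \eqref{localOsc} and the first inequality in \eqref{compare}. The second follows from \eqref{interpEst} and (E2). Combining it with the display above, we find
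$$
E(f)\le CN^k\liminf_{n\to\infty}\rho^n\sum_{w\in S^n}V(f_w)+C(\rho\ell)^{-k}E(f).
$$
We obtain \eqref{reverse} by fixing $k$ with $C(\rho\ell)^{-k}\le1/2$.
\end{proof}

The next statement is a version of the comparability theorem in \cite{MS}.

\begin{cor}\label{CompareCor}
If $E'$ is another $p$-energy on $K$, with factor $\rho'$, then $\rho'=\rho$ and $C^{-1}E\le E'\le CE$ for a constant $C$ depending on $E$ and $E'$.
\end{cor}
\begin{proof}
Suppose $\rho<\rho'$ and $E'(f)<\infty$. Applying \eqref{compare} to $E'$ shows $B_n(f)\to0$. Thus $E(f)=0$ and $f$ is constant, which contradicts (E1) for $E'$. The case $\rho'<\rho$ is excluded in the same way. Comparability now follows from \eqref{compare}.
\end{proof}

\section{Energy measures and Clarkson's inequality}\label{RankSec}
Let $\pi:\Sigma\to K$ send an address to its point. We regard each function on $K$ as a function on $\Sigma$ by composing it with $\pi$.

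\subsection{The chain rule}
Suppose $u=(u^1,\dots,u^d)\in\F^d$ and $\nu=\Gamma_{u^1}+\dots+\Gamma_{u^d}$. If $\nu([w])>0$, then
$$
|\xi|_w=\left(\frac{\Gamma_{\xi\cdot u}([w])}{\nu([w])}\right)^{1/p}
$$
is a seminorm on $\R^d$ which is at most $|\xi_1|+\dots+|\xi_d|$. Applying the martingale convergence theorem for rational $\xi$, we see that along $\nu$ almost every $\omega\in\Sigma$ these seminorms converge locally uniformly to a seminorm $|\cdot|_\omega$. In addition,
$$
d\Gamma_{\xi\cdot u}(\omega)=|\xi|_\omega^p\,d\nu(\omega),\quad\xi\in\R^d.
$$

\begin{lem}\label{ChainLem}
Choose a point $x_w$ in each cell $K_w$. If $P$ is a polynomial on $\R^d$, then $P(u)\in\F$ and
\begin{equation}\label{linearize}
\lim_{n\to\infty}\rho^n\sum_{w\in S^n}E\big(P(u_w)-DP(u(x_w))\cdot u_w\big)=0.
\end{equation}
Furthermore, for each $\Phi\in C^1(\R^d)$,
\begin{equation}\label{chain}
E(\Phi(u))\le\int_\Sigma|D\Phi(u)|_\omega^p\,d\nu.
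\end{equation}
\end{lem}
\begin{proof}
Each polynomial is a finite sum of terms $h(\xi\cdot y)$, where $h$ is a polynomial in one variable. By Minkowski's inequality, it suffices to prove \eqref{linearize} for one such term. Put $g=\xi\cdot u$. The Lipschitz constant of $t\mapsto h(t)-h'(g(x_w))t$ on the interval $g(K_w)$ tends to $0$ as $n\to\infty$, uniformly in $w\in S^n$. So \eqref{linearize} follows from (E3) and \eqref{selfsim}.

By \eqref{linearize} and bounded convergence,
$$
E(P(u))=\lim_{n\to\infty}\sum_{w\in S^n}|DP(u(x_w))|_w^p\,\nu([w])=\int_\Sigma|DP(u)|^p_\omega\,d\nu.
$$
To get \eqref{chain}, we approximate $\Phi$ by polynomials in the $C^1$ norm of a cube containing $u(K)$ and use (E2).
\end{proof}

\subsection{Blow-up}
The proof below shows that a pair of functions with independent differentials would behave on small cells like the two coordinates of the plane. By \eqref{rhoBounds}, the carpet is too small for this. In the first step we use lower semicontinuity to find cells on which a given function almost minimizes energy, an idea which goes back to Cheeger \cite{Ch}.

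\begin{proof}[Proof of Theorem \ref{RankThm}]
Let $u=(f,g)$. It suffices to show that $|\cdot|_\omega$ fails to be a norm for $\nu$ almost every $\omega$. For then $|\xi|_\omega=|\xi_1\alpha+\xi_2\beta|$ with $\alpha=|e_1|_\omega$ and $\beta=\pm|e_2|_\omega$, where the sign is positive exactly when $|e_1+e_2|_\omega=|e_1|_\omega+|e_2|_\omega$.

Suppose instead that $|\cdot|_\omega$ is a norm on a set of positive measure. This set contains a Lebesgue point, with respect to cylinders, of the map $\omega\mapsto|\cdot|_\omega$. Let $|\cdot|_*$ be the norm at this point, and put
$$
\Delta(\omega)=\max_{|\xi|=1}\big||\xi|_\omega-|\xi|_*\big|.
$$
We fix unit vectors $\xi^1,\xi^2$ at which $|\cdot|_*^p$ is differentiable and has linearly independent gradients $b^1,b^2$. They exist because a norm is not constant along any line. In this proof, $C$ may also depend on these choices.

\par 1. {\it Choice of a cell.} Let $\epsilon\in(0,1)$. After replacing $u$ by a multiple of $u_z$, where $[z]$ is a small cylinder about the Lebesgue point, we may assume
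$$
\nu(\Sigma)=1\quad\text{and}\quad\int_\Sigma\Delta\,d\nu\le\epsilon.
$$
For $w\in S^n$, set $\lambda_w=(V(f_w)+V(g_w))^{1/p}$ and $\Sigma(w)=\bigcup_{v\in S(w)}[v]$. As $u$ is continuous, $s_n=\max_{w\in S^n}\lambda_w$ tends to $0$. Define
$$
\delta_w=\sum_{j=1}^2\sup_\eta\left\{E(\xi^j\cdot u)-E(\xi^j\cdot u+\eta)\right\}\ge0,
$$
where $\eta\in\F$ satisfies $|\eta|\le s_n$ and $\eta_v=0$ for $v\in S^n\setminus S(w)$.

Sort the squares of level $n$ into nine classes according to their position modulo $3$. Within a class, the sets $S(w)$ are disjoint. Hence the corresponding perturbations can be added without violating $|\eta|\le s_n$, and their effects on the energy add up by \eqref{selfsim}. It follows that
$$
\sum_{w\in S^n}\delta_w\le9\sum_{j=1}^2\Big(E(\xi^j\cdot u)-\inf_{|\eta|\le s_n}E(\xi^j\cdot u+\eta)\Big),
$$
which tends to $0$ by (E2). In view of \eqref{reverse}, we can fix $n$ such that $\sum_w\delta_w\le\epsilon$ and $\rho^n\sum_w\lambda_w^p\ge c_0$. Then
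$$
\sum_{w\in S^n}\left(\nu(\Sigma(w))+\frac1\epsilon\int_{\Sigma(w)}\Delta\,d\nu+\frac{\delta_w}\epsilon\right)\le19\le\frac{19}{c_0}\sum_{w\in S^n}\rho^n\lambda_w^p.
$$
So there is $w\in S^n$ for which $\lambda=\lambda_w$ and $r=\rho^n\lambda^p$ are positive and
\begin{equation}\label{goodCell}
\nu(\Sigma(w))\le Cr,\qquad\int_{\Sigma(w)}\Delta\,d\nu+\delta_w\le C\epsilon r.
\end{equation}

Let $\varphi=I_na$, where $a$ equals $1$ at the vertices of $Q_w$ and $0$ at all others. Then $0\le\varphi\le1$, $\varphi_w=1$, $\varphi_v=0$ for $v\notin S(w)$, and $E(\varphi)\le C\rho^n$. With $U=(u-\overline{u_w})/\lambda$, we define two image measures on $\R^2$ and a pair of functions on $K$ by
$$
\mu_\epsilon=r^{-1}U_\#(\varphi^p\nu),\qquad\gamma_\epsilon=\rho^{-n}U_\#\Gamma_\varphi,\qquad y^\epsilon=(f^\epsilon,g^\epsilon)=U_w.
$$
The measures have mass at most $C$. The functions have mean zero and satisfy
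\begin{equation}\label{normalized}
V(f^\epsilon)+V(g^\epsilon)=1,\qquad y^\epsilon_\#(\Gamma_{f^\epsilon}+\Gamma_{g^\epsilon})\le\mu_\epsilon.
\end{equation}
In particular, their energies are at most $C$. Along a sequence $\epsilon\to0$, $\mu_\epsilon$ and $\gamma_\epsilon$ converge vaguely to finite measures $\mu$ and $\gamma$.

\par 2. {\it We claim that $\mu$ has a density $h$ with $h^{1/p}\in W^{1,p}(\R^2)$.} Fix $\Phi\in C_c^\infty(\R^2)$, and let $t>0$ be so small that $t|\Phi|\le1$ and $t|D\Phi|\le1$. Then $\eta=t\lambda\varphi^p\Phi(U)$ is allowed in the definition of $\delta_w$. We apply \eqref{chain} to the triple $(f,g,\varphi)$, whose measure is $\nu'=\nu+\Gamma_\varphi$. This bounds $E(\xi^j\cdot u+\eta)$ by $\int(X+Y)^pd\nu'$, where
$$
X=|\xi^j+t\varphi^pD\Phi(U)|_\omega\Big(\frac{d\nu}{d\nu'}\Big)^{1/p}\quad\text{and}\quad Y=pt\lambda\varphi^{p-1}|\Phi(U)|\Big(\frac{d\Gamma_\varphi}{d\nu'}\Big)^{1/p}.
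$$
Since $(X+Y)^p\le X^p+C(X^{p-1}Y+Y^p)$, H\"older's inequality leads to
\begin{align*}
-\frac{\delta_w}{r}&\le\frac1r\int_{\Sigma(w)}\left(|\xi^j+t\varphi^pD\Phi(U)|_\omega^p-|\xi^j|_\omega^p\right)d\nu\\
&\quad+Ct\Big(\int|\Phi|\,d\mu_\epsilon\Big)^{1-1/p}\Big(\int|\Phi|\,d\gamma_\epsilon\Big)^{1/p}+Ct^p\int|\Phi|^pd\gamma_\epsilon.
\end{align*}
By \eqref{goodCell}, we may replace $|\cdot|_\omega$ with $|\cdot|_*$ at a cost of $C\epsilon$. Therefore,
$$
-C\epsilon\le t\int b^j\cdot D\Phi\,d\mu_\epsilon+Ct\Big(\int|\Phi|\,d\mu_\epsilon\Big)^{1-1/p}\Big(\int|\Phi|\,d\gamma_\epsilon\Big)^{1/p}+o(t),
$$
where $o(t)$ depends on $\Phi$ but not on $\epsilon$. We send $\epsilon\to0$, divide by $t$, and send $t\to0$. As $\Phi$ may be replaced by $-\Phi$ and $b^1,b^2$ span $\R^2$,
$$
\Big|\int D\Phi\,d\mu\Big|\le C\Big(\int|\Phi|\,d\mu\Big)^{1-1/p}\Big(\int|\Phi|\,d\gamma\Big)^{1/p}.
$$

Thus the distributional gradient of $\mu$ is a finite measure, and so $\mu$ has a density $h\in BV(\R^2)$. Moreover, $|Dh|(B)\le C\mu(B)^{1-1/p}\gamma(B)^{1/p}$ for open sets $B$, and hence for Borel sets. It follows that $h\in W^{1,1}(\R^2)$. By differentiation of measures, $|Dh|\le Ch^{1-1/p}\gamma_a^{1/p}$ almost everywhere, where $\gamma_a\in L^1(\R^2)$ is the density of the absolutely continuous part of $\gamma$. The functions $(h+\tau)^{1/p}-\tau^{1/p}$ are then bounded in $W^{1,p}(\R^2)$ for $\tau>0$, which proves the claim.

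\par 3. {\it The case $\rho>1$.} By Lemma \ref{TraceLem}(iii), a subsequence of $y^\epsilon$ converges uniformly to a map $y:K\to\R^2$ with $\sum_{z\in S^k}(\diam y(K_z))^p\le C\rho^{-k}$ for all $k$. Hence
$$
\sum_{z\in S^k}(\diam y(K_z))^2\le
\begin{cases}
C\rho^{-2k/p},&p\le2,\\
C(N^{p-2}\rho^{-2})^{k/p},&p>2.
\end{cases}
$$
This tends to $0$ by \eqref{rhoBounds}. So $y(K)$ has Lebesgue measure zero, and $\mu(y(K))=0$. For each compact neighborhood $B$ of $y(K)$, \eqref{normalized} gives
$$
\limsup_{\epsilon\to0}\,(E(f^\epsilon)+E(g^\epsilon))\le\mu(B).
$$
These energies must therefore tend to $0$, which contradicts \eqref{normalized} and (E4).

\par 4. {\it The case $\rho\le1$.} Now $p<2$, and $h\in L^{p^*/p}(\R^2)$ by Sobolev's inequality. Lemma \ref{TraceLem}(iv) shows that the measures $y^\epsilon_\#m$ have bounded $q$th moments. So a subsequence converges weakly to a probability measure $\varpi$, and the moments of order at most $p$ converge as well. By \eqref{normalized}, $\varpi$ is not a point mass. Thus there is $\kappa>0$ such that all sufficiently small squares in $\R^2$ have $\varpi$ measure at most $1-\kappa$.

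Applying Lemma \ref{TraceLem}(iv) to $\Phi(y^\epsilon)$ and using \eqref{chain} and \eqref{normalized}, we find in the limit
$$
\Big\|\Phi-\int\Phi\,d\varpi\Big\|_{L^q(\varpi)}\le C\Big(\int_{\R^2}|D\Phi|^ph\,dx\Big)^{1/p},\quad\Phi\in C_c^\infty(\R^2).
$$
Tile $\R^2$ by squares $B$ of small side $\tau$, and let $3B$ be the concentric square of side $3\tau$. Choose $0\le\Phi\le1$ equal to $1$ on $B$ and supported in $3B$, with $|D\Phi|\le C/\tau$. Then
$$
\kappa\,\varpi(B)^{1/q}\le C\Big(\tau^{-p}\int_{3B}h\,dx\Big)^{1/p}\le C\Big(\int_{3B}h^{p^*/p}dx\Big)^{1/p^*}.
$$
Taking $q$th powers and summing over $B$ gives
$$
\kappa^q\le C\sup_B\Big(\int_{3B}h^{p^*/p}dx\Big)^{q/p^*-1}\int_{\R^2}h^{p^*/p}dx.
$$
The right side tends to $0$ with $\tau$ because $q>p^*$. This is again a contradiction.
\end{proof}

\subsection{The midpoint argument}
By Theorem \ref{RankThm}, $E^{1/p}$ is an $L^p$ seminorm on the span of any two functions. So Clarkson's inequalities \cite{Cl} hold for $E$. With $\theta=\max\{1,1/(p-1)\}$, they can be written as
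\begin{equation}\label{Clarkson}
E\Big(\frac{f+g}2\Big)^\theta+E\Big(\frac{f-g}2\Big)^\theta\le\Big(\frac{E(f)+E(g)}2\Big)^\theta,\quad f,g\in\F.
\end{equation}
We use \eqref{Clarkson} as in Lemma 2.1 of \cite{HS}, with near minimizers in place of minimizers. The outcome is a form of Mazur's lemma.

\begin{lem}\label{MidLem}
Suppose $G^{1/p}$ is a seminorm on $\F$ and $G$ is bounded by a multiple of $E$. If $f^n\to f$ uniformly and $\sup_nE(f^n)<\infty$, then $f\in\F$ and
$$
G(f)\le\liminf_{n\to\infty}G(f^n).
$$
\end{lem}
\begin{proof}
We have $f\in\F$ by (E2), and we may assume that $G(f^n)$ converges. Let $H_n$ be the convex hull of $\{f^k:k\ge n\}$. The numbers $d_n=\inf_{H_n}E$ increase to a finite limit. Choose $g^n\in H_n$ with $E(g^n)\le d_n+1/n$. For $k\ge n$, the midpoint of $g^n$ and $g^k$ belongs to $H_n$ and so has energy at least $d_n$. Inequality \eqref{Clarkson} then forces
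$$
\lim_{n\to\infty}\sup_{k\ge n}E(g^n-g^k)=0.
$$
Since $g^k\to f$ uniformly, (E2) gives $E(g^n-f)\to0$. As $G$ is convex, we conclude that $G(f)=\lim_nG(g^n)\le\lim_nG(f^n)$.
\end{proof}

In order to treat Theorems \ref{mainThm} and \ref{IsoThm} together, we will allow the competing energy to change with the scale.

\begin{defn}
A sequence $(G_j)_{j\ge0}$ of functionals on $\F$ is {\it admissible} if each $G_j^{1/p}$ is a seminorm invariant under $R_1$ and $R_2$, there is $\Lambda<\infty$ with $G_j\le\Lambda E$ for all $j$, and
\begin{equation}\label{family}
G_j(f)=\rho\sum_{i\in S}G_{j+1}(f_i),\quad f\in\F,\ j\ge0.
\end{equation}
\end{defn}

\begin{lem}\label{DeficitLem}
If $(G_j)$ is admissible and $G_j\le\Lambda E$ for all $j$, then $(\Lambda E-G_j)$ is admissible.
\end{lem}
\begin{proof}
Only the triangle inequality is in question. Fix $j$ and $u=(f,g)\in\F^2$, and let $\nu,\alpha,\beta$ be as in Theorem \ref{RankThm}. By \eqref{family}, $\rho^nG_{j+n}(\xi\cdot u_w)/\nu([w])$ defines a bounded martingale for each $\xi\in\R^2$. As before, we obtain seminorms $|\cdot|'_\omega$ with
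$$
G_j(\xi\cdot u)=\int_\Sigma(|\xi|'_\omega)^pd\nu\quad\text{and}\quad(|\xi|'_\omega)^p\le\Lambda|\xi_1\alpha+\xi_2\beta|^p.
$$
A seminorm which vanishes on the kernel of a linear functional is a multiple of the absolute value of that functional. So there is a measurable $\vartheta:\Sigma\to[0,\Lambda]$ such that
$$
(\Lambda E-G_j)(\xi\cdot u)=\int_\Sigma(\Lambda-\vartheta)|\xi_1\alpha+\xi_2\beta|^pd\nu,\quad\xi\in\R^2.
$$
Minkowski's inequality completes the proof.
\end{proof}

\begin{lem}\label{LipLem}
Suppose $(G_j)$ is admissible, $u\in\F^d$, and $\Phi:\R^d\to\R$ is $L$-Lipschitz for the maximum norm. Then $\Phi(u)\in\F$ and
$$
G_j(\Phi(u))\le d^{p-1}L^p\sum_{s=1}^dG_j(u^s).
$$
\end{lem}
\begin{proof}
Let $P$ be a polynomial whose partial derivatives are bounded by $L'$ on $u(K)$. Since $G_{j+n}\le\Lambda E$, \eqref{linearize} and \eqref{family} give
$$
G_j(P(u))=\lim_{n\to\infty}\rho^n\sum_{w\in S^n}G_{j+n}\big(DP(u(x_w))\cdot u_w\big)\le d^{p-1}(L')^p\sum_{s=1}^dG_j(u^s).
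$$
The same bound holds with $E$ in place of $G_j$. For each $L'>L$, $\Phi$ is a uniform limit on $u(K)$ of such polynomials. So the assertion follows from Lemma \ref{MidLem}.
\end{proof}

\section{Reflected crossings}\label{CrossSec}
Our goal in this section is to manufacture both a horizontal and a vertical ramp out of the reflected pieces of one function. This would be impossible on the square, where the pieces of $f(x)=x_1$ are all constant on vertical lines. We first show that the holes exclude such behavior.

A {\it potential} assigns a number to each vertical side of the squares $Q_i$, $i\in S$, in such a way that sides which intersect receive the same number. Its {\it jump} $J_i$ is the value on the right side of $Q_i$ minus the value on the left side. By (K1), a potential takes a single value along each vertical side of $Q$. Let
$$
\sigma=\min\Big\{\sum_{i\in S}|J_i|^p:\ \text{the potential is $0$ on $\{x_1=0\}$ and $1$ on $\{x_1=1\}$}\Big\}.
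$$
The jumps in the bottom row add up to $1$, so $\sigma>0$. The inequality $\rho\sigma\ge1$ is the classical bound obtained by short-circuiting; for the standard carpet and $p=2$ it reads $\rho\ge7/6$. We need it to be strict. The argument is in the spirit of Kajino's proof that the walk dimension of a carpet exceeds two \cite{Ka}.

\begin{lem}\label{ShortLem}
We have $\rho\sigma>1$.
\end{lem}
\begin{proof}
1. By truncating and averaging, we can choose a minimizing potential which takes values in $[0,1]$ and is invariant under $R_2$. In a column which contains all $\ell$ of its squares, the jumps are equal. We claim that they are not zero. Otherwise, let us form the convex combination, with weights $1-t$ and $t$, of the minimizer and the potential which is $0$ to the left of this column and $1$ to its right. Its cost is $(1-t)^p\sigma+\ell t^p$, which is less than $\sigma$ for small $t>0$.

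For a horizontal ramp $\psi$, define $T\psi$ by $(T\psi)_i=a_i+J_i\psi$, where $a_i$ is the value of the minimizer on the left side of $Q_i$. Two vertically adjacent squares have the same $a_i$ and the same $J_i$. Hence $T\psi$ is continuous. It is again a horizontal ramp, and
$$
E(T\psi)=\rho\sigma E(\psi).
$$

\par 2. The first column is full and $N<\ell^2$. So some full column other than the last contains a square $Q_i$ whose right neighbor is missing. Let $Q_v$ and $Q_w$ be the lowest and second lowest squares of level $2$ along the right side of $Q_i$. By step 1, $(T^2\psi)_v$ and $(T^2\psi)_w$ both equal $J\psi$ plus a constant, where $J\ne0$ does not depend on $\psi$.

Fix a vertical ramp $\chi$, and define $\eta$ by
$$
\eta_v=\psi\chi,\qquad\eta_w=\psi(1-\chi),\qquad\eta_z=0\ \text{ for all other }z\in S^2.
$$
The first two formulas agree on the common side of $Q_v$ and $Q_w$. They vanish on the left side, top and bottom of the rectangle $Q_v\cup Q_w$. Apart from its endpoints, the right side of this rectangle faces a hole and meets no other cell. Thus $\eta\in\F$, and $\eta$ vanishes on the vertical sides of $Q$.

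Apply Theorem \ref{RankThm} to the pair $(\psi,\psi\chi)$. For $0<t<1$, Taylor's theorem gives
\begin{align}\label{gain}
E(T^2\psi-tJ\eta)-E(T^2\psi)&=\rho^2|J|^p\int_\Sigma\left(|\alpha-t\beta|^p+|\alpha-t(\alpha-\beta)|^p-2|\alpha|^p\right)d\nu\nonumber\\
&\le\rho^2|J|^p\left(-ptE(\psi)+Ct^{\min\{p,2\}}(E(\psi)+E(\psi\chi))\right).
\end{align}

\par 3. Set
\begin{equation}\label{capacity}
\mathcal C^s=\inf\left\{E(f):f|_{\{x_s=0\}}=0,\ f|_{\{x_s=1\}}=1\right\},\quad s=1,2.
\end{equation}
These numbers are positive by Lemma \ref{TraceLem}(ii). Truncating and averaging shows that there is a minimizing sequence for $\mathcal C^1$ which consists of horizontal ramps $\psi$. Along it, $E(\psi\chi)$ is bounded by \eqref{product}. As $T^2\psi-tJ\eta$ is a competitor for $\mathcal C^1$, \eqref{gain} with a small fixed $t$ yields $\mathcal C^1<(\rho\sigma)^2\mathcal C^1$ in the limit.
\end{proof}

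Chaining reflected copies of a curve, as we do next, is a device which goes back to Barlow and Bass \cite{BB} and to Bourdon and Kleiner \cite{BK}. Those arguments also use reflections in the diagonals. Lemma \ref{ShortLem} will take their place.

\begin{prop}\label{CrossProp}
For each $M>0$, there is $k\in\N$ with the following property. If $V(f)=1$, $E(f)\le M$ and $Z$ is a crossing, then
$$
\osc_Z(f_z\circ R)\ge\ell^{-2k}
$$
for some $z\in S^k$ and $R\in\{\mathrm{id},R_1,R_2\}$.
\end{prop}
\begin{proof}
Suppose that for each $k$ there is a counterexample $(f^k,Z^k)$. We may assume $\overline{f^k}=0$. Our hypotheses are unaffected when the two coordinates are exchanged. So after passing to a subsequence, we may also assume that each $Z^k$ joins the bottom of $Q$ to the top. By Lemma \ref{TraceLem}(ii) and a diagonal argument, we can arrange that the mean of $f^k$ over each vertical side of each square converges. We will call the limit the {\it value} of that side.

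\par 1. {\it Vertical sides of the same level which intersect have the same value.} By (K3), it suffices to compare the left sides, and likewise the right sides, of two vertically adjacent squares $Q_v$ and $Q_w$ of level $n$. For $k>n$, let $z^1,\dots,z^L\in S^k$ label the $L=2\ell^{k-n}$ squares along these left sides, from bottom to top. They are all present by (K1). Put
$$
Z_j=F_{z^j}(R_2^jZ^k),\quad j=1,\dots,L.
$$
Consecutive sets $Z_j$ are mirror images in a horizontal line which they both meet, so they intersect. The oscillation of $f^k$ on each $Z_j$ is less than $\ell^{-2k}$. Hence $f^k$ is within $2\ell^{-k}$ of a constant $b_k$ on their union.

By Lemma \ref{TraceLem}(ii), the mean of $f^k$ over the left side of $Q_{z^j}$ is within $2\ell^{-k}+CE(f^k_{z^j})^{1/p}$ of $b_k$. We average over $j$ and use H\"older's inequality and \eqref{selfsim}. This shows that the means over the left sides of $Q_v$ and $Q_w$ are both within
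$$
2\ell^{-k}+C\left(\ell^{n}(\rho\ell)^{-k}M\right)^{1/p}
$$
of $b_k$. This quantity tends to $0$ as $k\to\infty$.

\par 2. Let $J(w)$ be the value of the right side of $Q_w$ minus the value of its left side. By step 1, the values of the vertical sides of the squares $Q_{wi}$, $i\in S$, form a potential. Along each vertical side of $Q_w$, this potential equals the value of that side. Therefore, $\sum_i|J(wi)|^p\ge\sigma|J(w)|^p$. Iterating and using Lemma \ref{TraceLem}(ii), we find for $w\in S^n$ that
$$
\sigma^j|J(w)|^p\le\sum_{z\in S^j}|J(wz)|^p\le C\rho^{-n-j}M,\quad j\in\N.
$$
Lemma \ref{ShortLem} now implies $J(w)=0$.

Since the squares of level $n$ are connected through sides, all their vertical sides have one common value $b$. By (E4) and Lemma \ref{TraceLem}(ii),
$$
\limsup_{k\to\infty}\int_K|f^k-b|^pdm=\limsup_{k\to\infty}N^{-n}\sum_{w\in S^n}\int_K|f^k_w-b|^pdm\le C(\rho N)^{-n}M.
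$$
The left side is at least $2^{-p}$, because $V(f^k)=1$. As $\rho N>1$, this is impossible for large $n$.
\end{proof}

\begin{cor}\label{RampCor}
For each $M>0$, there are $k\in\N$ and $C_M$ with the following property. If $V(f)=1$ and $E(f)\le M$, there are a horizontal ramp $\psi$ and a vertical ramp $\chi$ such that
$$
G_{j+k}(\psi)+G_{j+k}(\chi)+G_{j+k}(\psi\chi)\le C_MG_j(f)
$$
for every admissible sequence $(G_j)$ and every $j\ge0$.
\end{cor}
\begin{proof}
Take $k$ from Proposition \ref{CrossProp} and put $\delta=\ell^{-2k}$. Let $u\in\F^d$ list the $d=3N^k$ functions $f_z\circ R$ which occur there. Then
\begin{equation}\label{pieces}
\sum_{s=1}^dG_{j+k}(u^s)=3\rho^{-k}G_j(f).
\end{equation}
Choose $n$ so large that each $u^s$ oscillates by at most $\delta/8$ on each cell of level $n$. Define
$$
g(x)=\inf\sum_{r=1}^L|u(x^r)-u(x^{r-1})|_\infty,\quad x\in K.
$$
Here the infimum is over all finite chains $x^0,\dots,x^L=x$ which start on the left side of $Q$ and whose consecutive points lie in a common cell of level $n$. Clearly $g=0$ on the left side. Also $g\ge\delta/2$ on the right side. If not, the cells used by some chain would form a crossing on which each $u^s$ oscillates by at most $3\delta/4$.

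For $x,x'$ in a cell of level $n$, we have $|g(x)-g(x')|\le|u(x)-u(x')|_\infty$. So $g$ is continuous, and McShane's extension theorem gives $g_w=\Phi^w(u_w)$ for each $w\in S^n$, where $\Phi^w:\R^d\to\R$ is $1$-Lipschitz. We apply Lemma \ref{LipLem} to $G_{j+k+n}(g_w)$ and sum over $w$. By \eqref{selfsim}, \eqref{family} and \eqref{pieces}, $g\in\F$ and
$$
G_{j+k}(g)\le3d^{p-1}\rho^{-k}G_j(f).
$$
Note that this bound is independent of $n$.

Now let $\psi$ be the average of $\min\{1,2g/\delta\}$ and its composition with $R_2$. We construct $\chi$ in the same way, with chains which start on the bottom of $Q$. The required bounds for $\psi$, $\chi$ and $\psi\chi$ follow from Lemma \ref{LipLem}.
\end{proof}

\section{Uniqueness and symmetry}\label{UniqueSec}
We can now show that every function is an extremal of the sharp inequality.

\begin{prop}\label{RigidProp}
Suppose $(G_j)$ is admissible, and let $\Lambda$ be the smallest constant such that $G_j\le\Lambda E$ for all $j$. Then $G_0=\Lambda E$ on $\F$.
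\end{prop}
\begin{proof}
The deficits $D_j=\Lambda E-G_j$ form an admissible sequence by Lemma \ref{DeficitLem}. Let $\epsilon>0$. As $\Lambda$ is sharp, there are $j$ and $g\in\F$ with $E(g)=1$ and $D_j(g)\le\epsilon$. By \eqref{reverse}, we can choose $n\ge1/\epsilon$ so that
$$
\rho^n\sum_{w\in S^n}\left(E(g_w)+\frac1\epsilon D_{j+n}(g_w)\right)\le2\le M\rho^n\sum_{w\in S^n}V(g_w),
$$
where $M=2/c_0$. Hence a multiple $h$ of one of the functions $g_w$ satisfies
$$
V(h)=1,\qquad E(h)\le M,\qquad D_{j+n}(h)\le M\epsilon.
$$
Since $M$ does not depend on $\epsilon$, Corollary \ref{RampCor} provides ramps $\psi$ and $\chi$ and a level $l=j+n+k\ge1/\epsilon$ such that
$$
E(\psi)+E(\chi)+E(\psi\chi)\le C\quad\text{and}\quad D_l(\psi)+D_l(\chi)+D_l(\psi\chi)\le C\epsilon.
$$

Now let $f\in\F$ be arbitrary, and form $f^\epsilon=I_la^f_l$ with these ramps. Then $f^\epsilon\to f$ uniformly as $\epsilon\to0$. By \eqref{interpEst} and \eqref{compare}, $E(f^\epsilon)\le CE(f)$ and
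$$
D_0(f^\epsilon)=\rho^l\sum_{w\in S^l}D_l(f^\epsilon_w)\le C\epsilon B_l(f)\le C\epsilon E(f).
$$
Lemma \ref{MidLem} gives $D_0(f)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainThm}]
By Corollary \ref{CompareCor}, $E'$ is finite exactly on $\F$, and the constant sequence $G_j=E'$ is admissible. So $E'=\Lambda E$ by Proposition \ref{RigidProp}, and $\Lambda>0$ by comparability.
\end{proof}

\begin{proof}[Proof of Corollary \ref{SymmCor}]
Conjugation by $O$ permutes the maps $F_i$, and it also permutes the reflections $R_1,R_2$. In particular, $O$ preserves $m$, and $f\mapsto E(f\circ O)$ is a $p$-energy. By Theorem \ref{mainThm}, it equals $\Lambda E$ for some $\Lambda>0$. As $O^4$ is the identity, $\Lambda=1$.
\end{proof}

\section{Restoration of isotropy}\label{IsoSec}
In this section, we assume the hypotheses of Theorem \ref{IsoThm}. Since $p\ge2$, \eqref{rhoBounds} gives $\rho>1$. For $u\in\mathrm{Lip}(P_n)$, set
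$$
A_n(u)=(\rho\ell^{2-p})^n\int_{P_n}\|Du\|^pdx=\rho^n\sum_{w\in S^n}\int_Q\|D(u_w)\|^pdx.
$$
We will see that the $\Gamma$-limits of these functionals form admissible sequences.

Fix a free ultrafilter $\U$ on $\N$. We extend each $f\in C(K)$ continuously to $Q$. For $u^n\in\mathrm{Lip}(P_{n-j})$, $n\ge j$, we write $u^n\to f$ if $\lim_\U\sup_{P_{n-j}}|u^n-f|=0$. This does not depend on the extension, because $P_n$ decreases to $K$. Define
$$
G_j(f)=\inf\Big\{\lim_\U A_{n-j}(u^n):\ u^n\to f\Big\},\quad f\in\F.
$$

\begin{lem}\label{GammaLem}
The sequence $(G_j)$ is admissible.
\end{lem}
\begin{proof}
Let $L_nf$ be the function on $P_n$ which is bilinear on each square of level $n$ and equals $a^f_n$ at the vertices. Then $L_{n-j}f\to f$, and $A_n(L_nf)\le CE(f)$ by \eqref{compare}. Here and below, $C$ may also depend on $\|\cdot\|$. Thus $G_j\le CE$ for all $j$. It is clear that $G_j^{1/p}$ is a seminorm, and it is invariant under $R_1$ and $R_2$ by our assumption on $\|\cdot\|$. Since $A_n(u)=\rho\sum_iA_{n-1}(u_i)$, we also have $G_j(f)\ge\rho\sum_iG_{j+1}(f_i)$.

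For the reverse inequality, we use the usual gluing argument from $\Gamma$-convergence. Choose sequences $u^{n,i}\in\mathrm{Lip}(P_{n-j-1})$ with $u^{n,i}\to f_i$, and let $v^n$ equal $u^{n,i}\circ F_i^{-1}$ on $F_i(P_{n-j-1})$. This function may jump across the grid $X=\bigcup_i\partial Q_i$. Given $\delta>0$, (E1) and (E3) provide $\zeta\in\F$ with values in $[0,1]$ which is $0$ within distance $\delta$ of $X$ and $1$ beyond distance $2\delta$. Put $\zeta^n=L_{n-j}\zeta$. For large $n$, it vanishes near $X$, so
$$
u^n=\zeta^nv^n+(1-\zeta^n)L_{n-j}f
$$
is Lipschitz. Moreover, $u^n\to f$ and
$$
Du^n=\zeta^nDv^n+(1-\zeta^n)DL_{n-j}f+(v^n-L_{n-j}f)D\zeta^n.
$$
The last term contributes nothing in the limit, as $A_{n-j}(\zeta^n)$ is bounded. For large $n$, the middle term is supported within distance $3\delta$ of $X$. If $4\delta<\ell^{-k}$, Minkowski's inequality and \eqref{localOsc} therefore give
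$$
G_j(f)^{1/p}\le\Big(\rho\sum_{i\in S}\lim_\U A_{n-j-1}(u^{n,i})\Big)^{1/p}+C\Big(\rho^k\sum_{w\in S^k,\ Q_w\cap X\ne\emptyset}E(f_w)\Big)^{1/p}.
$$
The final term tends to $0$ as $k\to\infty$, by Proposition \ref{BoundaryProp} applied to each $f_i$. We conclude by taking the infimum over the sequences $u^{n,i}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IsoThm}]
By Lemma \ref{GammaLem} and Proposition \ref{RigidProp}, $G_0=\Lambda E$ for some $\Lambda\ge0$. Put $\kappa^s=\lim_\U(\rho\ell^{2-p})^nc_n^s$. We claim that
\begin{equation}\label{limitCond}
\kappa^s=\Lambda\,\mathcal C^s>0,\quad s=1,2,
\end{equation}
where $\mathcal C^s$ is defined in \eqref{capacity}. Corollary \ref{SymmCor} gives $\mathcal C^1=\mathcal C^2$. So \eqref{limitCond} implies $\lim_\U c_n^1/c_n^2=1$ for every free ultrafilter $\U$, which proves the theorem.

\par 1. Suppose $f\in\F$ is a competitor for $\mathcal C^s$ and $u^n\to f$. Let $\epsilon_n=\sup_{P_n}|u^n-f|$. When $\epsilon_n<1/2$, the truncation of $(u^n-\epsilon_n)/(1-2\epsilon_n)$ to $[0,1]$ is a competitor for $c_n^s$. It follows that $\kappa^s\le G_0(f)$, and so $\kappa^s\le\Lambda\,\mathcal C^s<\infty$.

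\par 2. Choose competitors $u^n$ for $c_n^s$ with $0\le u^n\le1$ and $\lim_\U A_n(u^n)=\kappa^s$. We restrict $n$ to a set in $\U$ on which $A_n(u^n)$ is bounded. For a vertex $x$ of level $n$, let $a^n(x)$ be the mean of $u^n$ over the union of the squares which contain $x$. Poincar\'e's inequality on pairs of adjacent squares and (K3) give
\begin{equation}\label{coarse}
\rho^n\sum_{w\in S^n}(\osc_wa^n)^p\le CA_n(u^n).
\end{equation}
By \eqref{interpEst}, Lemma \ref{TraceLem}(iii) and (E2), the functions $I_na^n$ converge uniformly along $\U$ to some $f$ with $E(f)\le C\kappa^s$.

Let $b^n$ be the bilinear interpolant of $a^n$ on $P_n$. Since $\osc_wa^n\le C\rho^{-n/p}$, we have $b^n\to f$. Poincar\'e's inequality on the squares along the sides $x_s=0$ and $x_s=1$ shows that $b^n$ is within $C\rho^{-n/p}$ of the prescribed values there. Hence $f$ is a competitor for $\mathcal C^s$. In particular, $0<\mathcal C^s\le C\kappa^s$.

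\par 3. Poincar\'e's inequality also gives $\int_Q|u^n_w-b^n_w|^pdx\le C\rho^{-n}$ for each $w\in S^n$. Set $\tau_n=\rho^{-n/(2p)}$ and
$$
\tilde u^n=\max\{b^n-\tau_n,\min\{u^n,b^n+\tau_n\}\}.
$$
Then $\tilde u^n\to f$. By Chebyshev's inequality, the set in $Q$ where $\tilde u^n_w\ne u^n_w$ has area at most $C\rho^{-n/2}$. On this set, $\|D(\tilde u^n_w)\|\le C\osc_wa^n$. In view of \eqref{coarse},
$$
A_n(\tilde u^n)\le(1+C\rho^{-n/2})A_n(u^n).
$$
Therefore $\Lambda\,\mathcal C^s\le G_0(f)\le\kappa^s$, which completes the proof of \eqref{limitCond}.
\end{proof}

\appendix
\section{Energy near the boundary}
Here we check that energy does not concentrate on $\partial Q$. Statements of this type are known for the fully symmetric energies considered in \cite{BBKT,Hi,MS}. The proof below needs only the two reflections in (E6).

\begin{prop}\label{BoundaryProp}
For each $f\in\F$,
$$
\lim_{k\to\infty}\rho^k\sum_{w\in S^k,\ Q_w\cap\partial Q\ne\emptyset}E(f_w)=0.
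$$
\end{prop}
\begin{proof}
The four sides are treated alike, so we consider the bottom one. Let $b_k$ be the sum of $\rho^kE(f_w)$ over the bottom row of squares of level $k$. By (E5), $b_k$ decreases to some $b\ge0$.

The bottom row of level $k-1$ consists of $\ell$ rows of level $k$. The highest of these is full by (K1), and it carries energy at most $b_{k-1}-b_k$. Let $\phi_k:K\to K$ fold the $\ell-1$ lower rows onto this row by successive reflections in the horizontal grid lines, leaving the rest of $K$ fixed. This map is continuous. It sends each cell in the lower rows onto the cell of the full row in the same column, by a translation or by a translation composed with a rescaling of $R_2$. Hence
$$
E(f\circ\phi_k)\le E(f)-b_k+(\ell-1)(b_{k-1}-b_k).
$$
As $f\circ\phi_k\to f$ uniformly, (E2) gives $E(f)\le E(f)-b$. Thus $b=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} M. T. Barlow and R. F. Bass. The construction of Brownian motion on the Sierpinski carpet. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} 25 (1989), 225--257.

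\bibitem{BBKT} M. T. Barlow, R. F. Bass, T. Kumagai and A. Teplyaev. Uniqueness of Brownian motion on Sierpi\'nski carpets. {\it J. Eur. Math. Soc.} 12 (2010), 655--701.

\bibitem{BHHW1} M. T. Barlow, K. Hattori, T. Hattori and H. Watanabe. Restoration of isotropy on fractals. {\it Phys. Rev. Lett.} 75 (1995), 3042--3045.

\bibitem{BHHW2} M. T. Barlow, K. Hattori, T. Hattori and H. Watanabe. Weak homogenization of anisotropic diffusion on pre-Sierpi\'nski carpets. {\it Comm. Math. Phys.} 188 (1997), 1--27.

\bibitem{BK} M. Bourdon and B. Kleiner. Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups. {\it Groups Geom. Dyn.} 7 (2013), 39--107.

\bibitem{Ch} J. Cheeger. Differentiability of Lipschitz functions on metric measure spaces. {\it Geom. Funct. Anal.} 9 (1999), 428--517.

\bibitem{Cl} J. A. Clarkson. Uniformly convex spaces. {\it Trans. Amer. Math. Soc.} 40 (1936), 396--414.

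\bibitem{EM} S. Eriksson-Bique and M. Murugan. On the energy image density conjecture of Bouleau and Hirsch. Preprint, 2025.

\bibitem{HPS} P. E. Herman, R. Peirone and R. S. Strichartz. $p$-energy and $p$-harmonic functions on Sierpinski gasket type fractals. {\it Potential Anal.} 20 (2004), 125--148.

\bibitem{Hi} M. Hino. Upper estimate of martingale dimension for self-similar fractals. {\it Probab. Theory Related Fields} 156 (2013), 739--793.

\bibitem{HS} R. Hynd and F. Seuffert. On the symmetry and monotonicity of Morrey extremals. {\it Commun. Pure Appl. Anal.} 19 (2020), 5285--5303.

\bibitem{Ka} N. Kajino. An elementary proof that walk dimension is greater than two for Brownian motion on Sierpi\'nski carpets. {\it Bull. Lond. Math. Soc.} 55 (2023), 508--521.

\bibitem{Ki} J. Kigami. {\it Conductive homogeneity of compact metric spaces and construction of $p$-energy.} Mem. Eur. Math. Soc. 5, 2023.

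\bibitem{KZ} S. Kusuoka and X. Y. Zhou. Dirichlet forms on fractals: Poincar\'e constant and resistance. {\it Probab. Theory Related Fields} 93 (1992), 169--196.

\bibitem{MS} M. Murugan and R. Shimizu. First-order Sobolev spaces, self-similar energies and energy measures on the Sierpi\'nski carpet. {\it Comm. Pure Appl. Math.} 78 (2025).

\bibitem{Sh} R. Shimizu. Construction of $p$-energy and associated energy measures on Sierpi\'nski carpets. {\it Trans. Amer. Math. Soc.} 377 (2024), 951--1032.

\end{thebibliography}

\end{document}
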